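\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}
\title{Non-orientable Brownian Surfaces via Doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that uniform bipartite quadrangulations of any closed non-orientable surface have a scaling limit in the Gromov--Hausdorff--Prokhorov sense. The proof uses a combinatorial analogue of Cardy's doubling trick. It also gives the following properties of the limit:

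1) it is an explicit function of a Brownian snake on a random metric graph,

2) it is homeomorphic to the given surface and has Hausdorff dimension $4$,

3) its orientation cover is the limit of the orientation covers of the quadrangulations.

As an application, we find the law of the length of the shortest non-contractible loop through a typical point of the Brownian projective plane.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
Random quadrangulations are the basic discrete model of two-dimensional pure gravity. Fix a closed connected surface $\Sigma$, and let $Q_n$ be uniform among the rooted bipartite quadrangulations of $\Sigma$ with $n$ faces. Write $d_{Q_n}$ for the graph distance and $\mu_n$ for the uniform probability on the vertices. The central question is whether
\begin{equation}\label{space}
\big(V(Q_n),\ \beta_n^{-1}d_{Q_n},\ \mu_n\big),\qquad \beta_n:=(8n/9)^{1/4},
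\end{equation}
converges in law in the Gromov--Hausdorff--Prokhorov (GHP) topology. For orientable $\Sigma$ it does, and the limit is called the Brownian surface. This was established in three steps:
\begin{itemize}
\item Step 1: Encoding a pointed quadrangulation by a one-face map with integer labels, which record the distances to the marked vertex.
\item Step 2: Finding the scaling limit of the labelled map.
\item Step 3: Showing that, in the limit, the distance between two arbitrary points is a definite function of the labelled map.
\end{itemize}
On the sphere, Step 1 is the Cori--Vauquelin--Schaeffer bijection, Step 2 is due to Chassaing and Schaeffer \cite{CS}, and Step 3 is the theorem of Le Gall \cite{LG13} and Miermont \cite{Mie13}. In higher genus the three steps were carried out by Chapuy, Marcus and Schaeffer \cite{CMS}, by Bettinelli \cite{Bet10}, and by Bettinelli and Miermont \cite{BM22}.

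Less is known for {\bf non-orientable surfaces}. Chapuy and Do{\l}\k{e}ga \cite{CD} solved Step 1 and deduced the convergence of the radius and of the distance profile seen from one vertex. Bettinelli \cite{Bet22} extended their bijection to general maps. The convergence of \eqref{space} is left open in \cite{CD} and \cite{BM22}. To our knowledge, uniqueness of the subsequential limits has not been proved for any non-orientable surface, even the projective plane.

The obstacle is chirality. To rebuild a quadrangulation from its labelled map, one joins each corner to the \emph{next} corner with a smaller label. The mirror rule uses the \emph{previous} such corner. On a non-orientable surface both rules have to be used. They meet along level lines of the distance function, which are fractal, whereas the gluing method of \cite{BM22} works along geodesics.

Boundary conformal field theory has a similar difficulty, since its holomorphic and antiholomorphic halves are coupled. {\bf Cardy's doubling trick} \cite{Car} turns the two halves into a single chiral object on the doubled surface. Wu \cite{Wu} made this rigorous in Liouville theory. He cuts the annulus into pieces and uses the trick to read each piece off the theory without boundary, which was already solved. Our use of the orientation cover is an analogue of this trick for maps. The two rules on $\Sigma$ become one rule on the orientation cover, and we read each piece of the cover off the solved case of the sphere. No theorem on Liouville theory is used.

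From now on $\Sigma$ is a sphere with $h\geq1$ crosscaps, unless stated otherwise. Its orientation cover is $\wt\Sigma$, with deck involution $\sigma$.

\begin{theorem}\label{main}
For every $h\geq1$, the space \eqref{space} converges in law in the GHP topology, as $n\to\infty$, to the space $(S,D,\mu)$ of Definition \ref{defS}.
\end{theorem}
This is proved in Section \ref{proofmain}.

\begin{theorem}\label{topology}
Almost surely, $S$ is homeomorphic to $\Sigma$ and has Hausdorff dimension $4$.
\end{theorem}

\begin{theorem}\label{cover}
Let $\wt Q_n$ be the lift of $Q_n$ to $\wt\Sigma$, rescaled as in \eqref{space}. Jointly with Theorem \ref{main}, it converges in law in the GHP topology to the orientation cover of $S$, with the lifted length metric and probability measure. The length of the shortest one-sided cycle of $Q_n$, divided by $\beta_n$, converges in law to the length of the shortest one-sided loop of $S$, which is positive.
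\end{theorem}
These two theorems are proved in Section \ref{prooftop}. For the projective plane we also obtain an exact formula, proved in Section \ref{application}.

\begin{theorem}\label{exact}
Let $h=1$, and let $L$ be the length of the shortest non-contractible loop of $S$ through a point sampled from $\mu$. Then
\[ L\overset{\rm law}{=}(1+U)\,\widehat R, \]
where $U$ is uniform on $[0,1]$, and $\widehat R$ is an independent size-biased copy of the distance between two uniform points of the Brownian sphere of volume $1$.
\end{theorem}

\begin{remark}
We treat closed surfaces and quadrangulations only. Non-orientable surfaces with boundary, other classes of maps, and the identification of $S$ with a Liouville quantum gravity surface are not addressed.
\end{remark}

\subsection{Outline of the proof}
\begin{itemize}
\item {\bf Step 1.} Each level loop of a labelled map on $\Sigma$ has two lifts to $\wt\Sigma$. We choose one by a fair coin and apply the usual chiral rule along it. The result is an exactly uniform quadrangulation (Section \ref{doubling}). This random rule is invariant in law under reflection, so there is no interface between a left-handed and a right-handed region.
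\item {\bf Step 2.} We take the limit of the labelled map and define a candidate distance $\wt D$ on its double. Every subsequential limit $d$ of the graph distances satisfies $d\leq\wt D$ (Section \ref{continuum}).
\item {\bf Step 3.} On the sphere, the random rule and the chiral rule produce quadrangulations with the same law. With the inequality of Step 2, this forces them to have the same limit \emph{as functions of the labelled tree} (Section \ref{sphere}).
\item {\bf Step 4.} We cut the double into plane trees. Inside one tree, the coins differ from those of a sphere only through correlations between at most two long arcs at each level. A small ball away from finitely many geodesics meets only one of these arcs, so it can be copied into a uniform planar quadrangulation (Section \ref{pieces}).
\item {\bf Step 5.} We determine the zeros of $d$, deduce that $d=\wt D$ locally away from those geodesics, and then that $d=\wt D$ everywhere (Section \ref{identification}).
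\end{itemize}
The counting estimates are collected in the Appendix.

\subsection{Related work}
Level loops, and the idea of directing them, come from \cite{CD,Bet22}, where the directions are fixed by an exploration of the map. Proposition \ref{closure} is a randomized variant of those bijections. The decomposition along a scheme is from \cite{CMS,Bet10} and was applied to non-orientable surfaces in \cite{CD}. Cutting along geodesics to the marked vertex is the method of \cite{BM17,BM22}. Upgrading an inequality between metrics to an equality by comparing laws is Le Gall's argument for universality \cite{LG13}. Our use of Moore's theorem follows Le Gall and Paulin \cite{LGP}; the topology in the orientable case is due to Bettinelli \cite{Bet12}. Guitter \cite{Gui} computed the law of non-contractible loops on the torus.

On the continuum side, Wu's annulus formula is an input to the law of the modulus of the Brownian annulus \cite{ARS}, and the bootstrap for surfaces with boundary is developed in \cite{GRW}. Liouville theory on non-orientable surfaces is studied in physics in \cite{Hik,CER}. The spaces constructed here are the natural candidates for its geometry at $\gamma=\sqrt{8/3}$.

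\section{Labelled maps and the Brownian sphere}
This section fixes conventions and states the two main results that we take from the literature.

\subsection{Maps on general surfaces}
A map is a cellular embedding of a finite graph in a closed surface, up to homeomorphism. A flag is an edge together with one of its ends and one of its sides, and a rooted map has a distinguished flag. Automorphisms act freely on flags. Forgetting the root of a uniform rooted map therefore gives the law proportional to $1/|\Aut|$. For maps with any decoration, \emph{uniform} refers to this law.

A {\bf labelled map} has integer labels $\ell$ on its vertices, defined up to a common shift, which differ by at most $1$ along each edge. It is \emph{unicellular} if it has one face. The \emph{contour} of a face is the cyclic sequence of its corners and sides.

\begin{theorem}[\cite{CS,CMS,CD}]\label{count}
On every closed surface, the number of rooted bipartite quadrangulations with $n$ faces and a marked vertex is twice the number of rooted labelled unicellular maps with $n$ edges.
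\end{theorem}
These objects have $8n$ and $4n$ flags respectively. The theorem thus says that the sums of $1/|\Aut|$ over the two unrooted families are equal.

\subsection{The Brownian sphere}
For a continuous function $Z$ on a circle, put
\[ D^\circ(s,t)=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\Big), \]
where $[s,t]$ and $[t,s]$ are the two arcs between $s$ and $t$. Given also an equivalence relation $\approx$, put
\begin{equation}\label{chain}
D[Z,\approx](s,t)=\inf\Big\{\sum_{i=1}^kD^\circ(s_i,t_i)\ :\ s\approx s_1,\ t_i\approx s_{i+1},\ t_k\approx t\Big\}.
\end{equation}
This is the largest pseudo-metric below $D^\circ$ that vanishes on $\approx$. We use the same definition on a union of two circles, with $D^\circ=\infty$ between different circles. We call $s$ a \emph{one-sided minimum} if $Z\geq Z_s$ on $[s,s+\eta]$ or on $[s-\eta,s]$ for some $\eta>0$.

Let $\mathbf e$ be the normalized Brownian excursion. Given $\mathbf e$, let $Z$ be the continuous centred Gaussian process with covariance $\min_{[s,t]}\mathbf e$, for $0\leq s\leq t\leq1$. It is H\"older of every order below $1/4$. Write $s\approx t$ if $\mathbf e_s=\mathbf e_t=\min_{[s,t]}\mathbf e$. The Brownian sphere is the quotient of $\T=\R/\Z$ by $D[Z,\approx]$, and its volume is the image of Lebesgue measure.

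For a map with $n$ edges we always divide contour time by $2n$, lengths in the labelled map by $\sqrt{2n}$, and labels and distances in the quadrangulation by $\beta_n$. Functions of corners are interpolated linearly in each variable, and their convergence is uniform.

\begin{theorem}\label{known}
{\bf (1)} \cite{LG13,Mie13} Take a uniform rooted labelled plane tree with $n$ edges and its Cori--Vauquelin--Schaeffer quadrangulation. The rescaled height, label and distance functions of the corners converge jointly in law to $(\mathbf e,Z,D[Z,\approx])$.

{\bf (2)} \cite{LG07,LGP} Almost surely, $D[Z,\approx](s,t)=0$ if and only if $s\approx t$ or $D^\circ(s,t)=0$. Each point of the sphere comes from at most three times. A time whose $\approx$-class is not a singleton is not a one-sided minimum of $Z$.

{\bf (3)} \cite[Section 6]{LG10} Almost surely, for each $\eta>0$ all balls of radius $r$ have volume $O(r^{4-\eta})$. In particular every set of positive volume has Hausdorff dimension at least $4$.
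\end{theorem}

\section{Doubling for labelled maps}\label{doubling}
\subsection{Level loops and the closure}
In this subsection the surface is arbitrary. Let $M$ be a labelled unicellular map with $n$ edges, shifted so that its smallest label is $1$.

A {\bf sector} of level $j\geq1$ is an interval of the contour, containing at least one side, whose two end corners have label $j$ and whose intermediate corners have labels greater than $j$. It may run all the way round the face. It is \emph{flat} if it has no intermediate corner, and \emph{raised} otherwise. Each corner with label greater than $j$ is intermediate in exactly one sector of level $j$. Each side of an edge with labels $j,j+1$ is an extreme side of exactly one raised sector of level $j$.

In each raised sector, draw a curve along the contour between the midpoints of the two extreme sides. These curves join up into closed curves, the {\bf level loops}. Up to isotopy, the loops of level $j$ are the boundary curves of a thin neighbourhood of the subgraph spanned by $\{\ell>j\}$. In a tree they correspond to the components of that subgraph.

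Let $o$ be a choice of direction for every level loop. The {\bf exit} of a raised sector is the end corner towards which its loop runs.

\begin{definition}
The closure $Q(M,o)$ is built as follows. Add a vertex $v_*$ with label $0$ inside the face, and join it by an arc to every corner with label $1$. For $j\geq1$, join every corner with label $j+1$ by an arc to the exit of its sector of level $j$. Then erase the edges of $M$.
\end{definition}

\begin{proposition}\label{closure}
The closure is a bipartite quadrangulation with $n$ faces, in which the labels are the distances to $v_*$. If $M$ is uniform and the directions are independent and fair given $M$, then $(Q(M,o),v_*)$ is a uniform pointed bipartite quadrangulation.
\end{proposition}
\begin{proof}
{\bf 1. The faces.} We draw the arcs level by level. The arcs to $v_*$ cut the face into one region for each sector of level $1$. Suppose that the ends $c,c'$ of a sector of level $j$ have been joined to the same target $u$, and that these two arcs and the sector bound an empty region. If the sector is flat, the region is a triangle. If it is raised, let $c'$ be the exit, and let $c_1,\dots,c_r$ be its corners with label $j+1$, listed from $c$ to $c'$. Their arcs to $c'$ cut the region into
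\begin{itemize}
\item a quadrangle $u\,c\,c_1\,c'$,
\item a digon between the arc $c_rc'$ and the side $c_rc'$,
\item the regions of the sectors $[c_i,c_{i+1}]$, to which the induction applies with target $c'$.
\end{itemize}
In the end every cell has exactly one side on $M$. An edge of $M$ with equal labels lies between two triangles. An edge with different labels is crossed by a level loop, which leaves a sector on one side and enters a sector on the other. Such an edge lies between a digon and a quadrangle. Erasing the edges of $M$ therefore gives $n$ faces of degree four, with labels $(j-1,j,j-1,j)$ in the first case and $(j-1,j,j+1,j)$ in the second.

Labels change by exactly one along arcs, and every vertex other than $v_*$ has a lower neighbour. So the closure is bipartite and the labels are the distances to $v_*$.

{\bf 2. Injectivity.} In any pointed bipartite quadrangulation, define the loops of level $j\geq1$ by joining, in each face, the midpoints of the sides with labels $j,j+1$. When a face has four such sides, pair them around the corners with label $j$. In the notation above, the curve of a sector can be drawn so that it crosses the arcs $c_1c',\dots,c_rc'$ in turn, turning around $c'$ between consecutive ones. Hence the level loops of $M$ are exactly those of its closure.

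We can now recover $M$ from $(Q,v_*,o)$. In a face $(j-1,j,j-1,j)$, draw the diagonal between the higher corners. In a face $(j-1,j,j+1,j)$, draw an edge parallel to the side through which the loop of level $j$ enters. Both constructions commute with isomorphisms. So $(M,o)\mapsto(Q,v_*,o)$ is injective and preserves the automorphism group and the number of loops.

{\bf 3. The law.} Give each directed object the weight $2^{-\#\text{loops}}/|\Aut|$. Summing over directions gives the weight $1/|\Aut|$ of the undirected object. By Theorem \ref{count} the two families have the same total weight. A weight-preserving injection between them is therefore a bijection, and the second claim follows.
\end{proof}

The number of vertices of $Q_n$ is fixed by Euler's formula, so forgetting $v_*$ gives the law of $Q_n$.

\begin{lemma}\label{bound}
For any directions, the two ends of a sector are at distance at most $2$ in the closure. If $m$ is the smallest label on a contour interval with ends $c,c'$, then
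\[ |\ell(c)-\ell(c')|\leq d_Q(c,c')\leq \ell(c)+\ell(c')-2m+2. \]
\end{lemma}
\begin{proof}
The two ends of a sector have the same target. The lower bound is clear. By downward induction on $j$, following the arcs from $c$ leads, at each label $1\leq j<\ell(c)$, to the exit of the sector of level $j$ that contains $c$. If $m\geq2$, the corners $c$ and $c'$ lie in the same sector of level $m-1$, so their chains meet at its exit. If $m=1$ they meet at $v_*$.
\end{proof}

\subsection{Passing to the double}
On an oriented surface every contour has a preferred direction, and the two sides of an edge are traversed in opposite directions. Running through each sector in the direction of the contour therefore gives a \emph{canonical direction} to each level loop. A choice of directions becomes a {\bf sign} $\eps(\lambda)\in\{+,-\}$ for each loop $\lambda$. Along a positive loop each corner is joined to the next corner with a smaller label, and along a negative loop to the previous one. For a plane tree, $\eps\equiv+$ is the Cori--Vauquelin--Schaeffer rule.

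Now let $M$ be drawn on $\Sigma$ and let $\wt M$ be its lift to $\wt\Sigma$. It has two faces, each a copy of the face of $M$, and $\sigma$ exchanges them.

\begin{proposition}[Doubling]\label{double}
Each level loop of $M$ lifts to two distinct level loops of $\wt M$. The choices of directions $o$ on $M$ correspond to the sign functions on $\wt M$ such that
\begin{equation}\label{odd}
\eps(\sigma\lambda)=-\eps(\lambda).
\end{equation}
The lift of $Q(M,o)$ is obtained by performing the closure with the signs $\eps$ in both faces of $\wt M$. If the directions are independent and fair, then so are the signs of any family of loops with distinct projections to $\Sigma$.
\end{proposition}
\begin{proof}
Since $\sigma$ reverses orientation, it reverses canonical directions. If it preserved a loop, it would act on that circle by reversing its direction, and so would have a fixed point. This is impossible. Each loop thus has two lifts, and a direction on it lifts to the canonical direction on exactly one of them. This gives \eqref{odd} and the last claim. Sectors, exits and arcs lift face by face.
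\end{proof}

Relation \eqref{odd} is the analogue of Cardy's trick here: the left-handed rule at a point is the right-handed rule at its mirror image. Lemma \ref{bound} holds in each face of $\wt M$.

\section{The continuum labelled map and its double}\label{continuum}
\subsection{Construction of the limit}
Let $M_n$ be a uniform labelled unicellular map on $\Sigma$ with $n$ edges. Removing leaves for as long as possible gives its \emph{core}. If $h\geq2$, erasing the vertices of degree two from the core gives the \emph{scheme} $\mathfrak s$, which we root at a uniform flag. If $h=1$ the core is a cycle. We then root the core at a uniform flag and keep only the root vertex, so that $\mathfrak s$ is a single one-sided loop.

An edge $e$ of $\mathfrak s$ stands for a path of $k_e$ edges. With $K=\sum k_e$, the map $M_n$ is obtained by grafting a plane tree in each of the $2K$ corners of the core. Follow the contour from the root. Let $X_n$ go up by one at each step away from the core, and down by one at every other step. This walk first hits $-2K$ at time $2n$. Let $Z_n$ be the label of the current corner minus that of the root.

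The continuum version is sampled as follows. Write $g_t$ for the centred Gaussian density of variance $t$.
\begin{itemize}
\item If $h\geq2$, choose a rooted unicellular map $\mathfrak s$ on $\Sigma$ with all degrees equal to $3$, edge lengths $\kappa_e>0$, and real vertex labels $\Lambda_v$ vanishing at the root. Their joint density is proportional to
\begin{equation}\label{density}
\kappa\, e^{-2\kappa^2}\prod_e g_{\kappa_e}(\Lambda_{e^+}-\Lambda_{e^-}),\qquad \kappa=\sum_e\kappa_e .
\end{equation}
If $h=1$, take the one-sided loop and omit the first factor $\kappa$. Let $\mathsf C$ be the resulting metric graph and $\pi:[0,2\kappa]\to\mathsf C$ its contour.
\item Extend $\Lambda$ to $\mathsf C$ by independent Brownian bridges along the edges.
\item Given these data, let $X$ be a Brownian motion from $0$, conditioned to first hit $-2\kappa$ at time $1$. Let $\underline X$ be its running minimum.
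\item Given all this, let $W$ be the continuous centred Gaussian process with covariance $\min_{[s,t]}(X-\underline X)$, and put $Z_s=\Lambda(\pi(-\underline X_s))+W_s$.
\end{itemize}
Call $s$ a \emph{floor time} if $X_s=\underline X_s$. For $s\leq t$ in $[0,1]$, write $s\approx t$ if
\begin{equation}\label{relation}
X_s=X_t=\min_{[s,t]}X,\qquad\text{or}\qquad s,t\text{ are floor times and }\pi(-X_s)=\pi(-X_t).
\end{equation}

For the double, take two circles $\wt\T=\T\times\{+,-\}$, exchanged by $\sigma$ and carrying the same functions $X$ and $Z$. The contour $\pi$ has two lifts to $\wt\Sigma$, one for each circle. Define $\approx$ on $\wt\T$ by using the first condition of \eqref{relation} within each circle, and the second condition with the lifted contours.

\begin{definition}\label{defS}
Let $D=D[Z,\approx]$ on $\T$ and $\wt D=D[Z,\approx]$ on $\wt\T$. The {\bf Brownian surface} of type $\Sigma$ is $S=\T/\{D=0\}$, with the metric $D$ and the image $\mu$ of Lebesgue measure. Its double $\wt S$ is defined in the same way from $\wt D$ and normalized Lebesgue measure.
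\end{definition}

Both pseudo-metrics are finite and continuous. Chains in \eqref{chain} can be lifted and projected, so
\begin{equation}\label{quotient}
D(s,t)=\min_{\pm}\wt D\big((s,+),(t,\pm)\big).
\end{equation}

\begin{proposition}\label{coding}
After rescaling, the scheme, the edge lengths, the labels along the core, $X_n$ and $Z_n$ converge jointly in law to $(\mathfrak s,(\kappa_e),\Lambda,X,Z)$.
\end{proposition}
This is the standard argument of \cite{CMS,Bet10,CD}. We give it in Appendix \ref{appendix}.

\subsection{Subsequential limits of the distances}
Realize $Q_n$ as the closure of $M_n$ with independent fair directions. Let $d_n$ be the rescaled distance in $\wt Q_n$ between corners of $\wt M_n$, viewed as a function on $\wt\T^2$.

\begin{lemma}\label{apriori}
The sequence $(d_n)$ is tight. Suppose that, along a subsequence, the convergence of Proposition \ref{coding} and $d_n\to d$ hold almost surely. Then $d$ is a continuous pseudo-metric with
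\begin{equation}\label{sandwich}
|Z_s-Z_t|\leq d(s,t)\leq \wt D(s,t),
\end{equation}
and the rescaled $\wt Q_n$ converges to $(\wt\T/\{d=0\},d)$ in the GHP sense. The same statements hold for the closures of uniform labelled plane trees with arbitrary signs, with $\mathbf e$ in place of $X$.
\end{lemma}
\begin{proof}
Lemma \ref{bound} and the triangle inequality bound the modulus of continuity of $d_n$ by a multiple of that of $Z_n$, up to $o(1)$. Some vertex is incident to both faces, so $d_n$ is also bounded by a multiple of the oscillation of $Z_n$, up to $o(1)$. This gives tightness, and $|Z_s-Z_t|\leq d\leq D^\circ$.

We check that $d$ vanishes on $\approx$. Suppose first that $X>X_s=X_t$ on $(s,t)$. Consider the excursion of $X_n$ above a height close to $X_s+\eta$ that straddles $(s+t)/2$. Its two ends are corners of one vertex, and they tend to $s,t$ as $n\to\infty$ and then $\eta\to0$. Hence $d(s,t)=0$. The local minima of $X$ are distinct, so the first case of \eqref{relation} reduces to at most two such intervals. In the second case, approximate the two contour positions on the core by corners of a single core vertex. Their times accumulate at floor times with the same heights as $s$ and $t$, and the first case finishes the argument. Maximality of $\wt D$ now gives \eqref{sandwich}.

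In unscaled units, $(i+X_n(i))/2$ of the first $i$ steps go up, and each of them discovers a new vertex outside the core. The core has $O(\sqrt n)$ vertices. So the uniform measure on vertices is, up to $o(1)$, the image of a measure on times that converges weakly to normalized Lebesgue measure. With the uniform convergence of $d_n$, this gives GHP convergence. The proof for trees is the same, without the core.
\end{proof}

\section{The Brownian sphere with random chirality}\label{sphere}
\begin{proposition}\label{random}
Theorem \ref{known}(1) remains true when the tree is closed with independent fair signs.
\end{proposition}
\begin{proof}
Let $(\mathbf e,Z,d)$ be a subsequential limit, and let $U,V$ be independent uniform times. By Lemma \ref{apriori}, $d\leq D[Z,\approx]$. By the last part of its proof, $d(U,V)$ is the limit in law of the rescaled distance between two independent uniform vertices of the closure.

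By Proposition \ref{closure}, the closure is a uniform planar quadrangulation, just as it is for $\eps\equiv+$. Theorem \ref{known}(1) then shows that $d(U,V)$ and $D[Z,\approx](U,V)$ have the same law. Two ordered random variables with the same law are almost surely equal. By continuity, $d=D[Z,\approx]$.
\end{proof}

\section{Cutting the double into planar pieces}\label{pieces}
\subsection{The pieces and their signs}
Call {\bf junctions} the lifts to $\wt M_n$ of the vertices of the scheme and of one middle vertex on each of its edges. With probability tending to one, the junctions cut the core of $\wt M_n$ into long paths with distinct ends. We call these paths \emph{spines}.

Consider a spine with ends $a,b$. The corresponding {\bf piece} $T$ consists of the spine and the trees grafted on its vertices other than $a$ and $b$. It is a plane tree, oriented by $\wt\Sigma$, in which $a$ and $b$ are leaves. Its other corners form two contour intervals $I$ and $J$ of $\wt M_n$, one on each side of the spine. Let $w$ be a vertex of the spine with the smallest label, and let $m$ be this label. We say that a corner is \emph{on the side of $a$} if its tree is grafted strictly between $a$ and $w$.

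A path in $\wt Q_n$ between vertices of $\wt M_n$ can be recorded as a sequence of corners. Each {\bf step} of the sequence joins two corners of one vertex, or the two ends of an arc, or two corners of minimal label in one face. The last kind of step passes through a lift of $v_*$. A step is {\bf internal} to $T$ in the following two cases:
\begin{itemize}
\item it joins two corners of a vertex of $T\setminus\{a,b\}$;
\item it is an arc between labels $j+1$ and $j$ whose sector of level $j$ is contained in $I$ or in $J$.
\end{itemize}
Consecutive internal steps belong to the same piece.

We now give signs to the level loops of the plane tree $T$. Such a loop corresponds to a level $j$ and a component $H$ of $T\cap\{\ell>j\}$. This component can be attached to the rest of $\wt M_n\cap\{\ell>j\}$ only at $a$ or $b$.
\begin{itemize}
\item[(i)] If $b\notin H$ and $H\neq\{a\}$, all the corners of $H\setminus\{a\}$ lie along one loop $\lambda(H)$ of level $j$ of $\wt M_n$. We give $H$ the sign of $\lambda(H)$.
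\item[(ii)] If $a,b\in H$, the corners of $H$ that belong to $I$ lie along one loop $\lambda(H)$ of level $j$ of $\wt M_n$. We give $H$ the sign of $\lambda(H)$.
\item[(iii)] Every other component receives a new independent fair sign.
\end{itemize}
Let $Q^{a,I}$ be the closure of $T$ with these signs. Exchanging $a$ with $b$, or $I$ with $J$, gives four planar quadrangulations for each piece.

\begin{lemma}\label{copy}
{\bf (1)} Given $M_n$ and its junctions, the signs that define $Q^{a,I}$ are independent and fair.

{\bf (2)} The ends of any arc internal to $T$ are at distance at most $3$ in $Q^{a,I}$.

{\bf (3)} Suppose that the upper corner of an internal arc is on the side of $a$, and that it belongs to $I$ or has label greater than $m$. Then this arc is an edge of $Q^{a,I}$.
\end{lemma}
\begin{proof}
(1) By Proposition \ref{double}, it suffices to show that the loops $\lambda(H)$ have distinct projections to $\Sigma$. Loops of different levels do, so fix the level. If $H$ contains neither $a$ nor $b$, it is a whole component of $\wt M_n\cap\{\ell>j\}$ and contains no junction. Its image under $\sigma$ lies in another piece. So its projection differs from that of every other component considered. Among the remaining components, only the one containing $a$ can fall under (i) or (ii).

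(2) The sector of the arc is also a sector of $T$. In $Q^{a,I}$ the upper corner is joined to one of its two ends, and these are within distance $2$ by Lemma \ref{bound}.

(3) Let $v$ be the upper vertex and $H$ its component in $T\cap\{\ell\geq\ell(v)\}$. If $b\notin H$, rule (i) applies. If $b\in H$, then $H$ contains the path from $v$ to $b$, and hence $w$. This gives $\ell(v)\leq m$. So the whole spine lies in $H$, the corner belongs to $I$ by assumption, and rule (ii) applies. In both cases the sector has the same exit in $\wt Q_n$ and in $Q^{a,I}$.
\end{proof}

\begin{lemma}\label{ac}
Root a piece at $a$ and subtract the label of $a$. Consider its rescaled size, its rescaled height and label functions, and the rescaled distances of $Q^{a,I}$. These data are tight. Every subsequential limit law is absolutely continuous with respect to the law of the corresponding data for a Brownian sphere whose volume is uniform in $(0,1)$.
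\end{lemma}
This follows from Proposition \ref{random}, Lemma \ref{copy}(1) and the local limit theorem. The details are in Appendix \ref{appendix}.

\subsection{The limit of the pieces}\label{setup}
From any sequence of values of $n$, extract a subsequence along which the data of Proposition \ref{coding}, the function $d_n$, and the four distance functions of every piece converge jointly in law. By Skorokhod's theorem we may assume that they converge almost surely. We work in this setting until the end of Section \ref{proofmain}, and write $d=\lim d_n$.

On each limiting spine, $\Lambda$ attains its minimum $m$ at a single interior point $w$, which is the limit of the discrete ones. The {\bf cut times} are the floor times that visit a junction or one of the points $w$. They correspond to finitely many heights of $X$, which are determined by $(\mathsf C,\Lambda)$. Almost surely each of these heights is taken at a single floor time. So there are finitely many cut times, the discrete times converge to them, and the trees grafted at the junctions have size $o(n)$.

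For each piece $T$, the intervals $I,J$ converge to intervals of $\wt\T$, denoted by the same letters. The cut times at $w$ divide them into open intervals $I_a,I_b$ and $J_a,J_b$. Gluing $I$ to $J$ at $a$ and at $b$ gives a circle $\T_T$. The height function of the piece is $X-\underline X$ plus the distance from $a$ along the spine, so the tree relation on $\T_T$ is the restriction of $\approx$. Let $D_T^\circ$ and $D_T=D[Z,\approx]$ be computed on $\T_T$. By Lemma \ref{ac}, \emph{all four distance functions of $T$ converge to $D_T$, and the conclusions of Theorem \ref{known}(2) and (3) hold on $\T_T$.}

Fix a cut time $\tau$ and one of the two directions on its circle. The corresponding {\bf seam} is the set of times $r$ such that $Z_r$ is the minimum of $Z$ on the arc running from $\tau$ to $r$ in that direction. Seams are closed, and we denote their finite union by $G$. For $r,r'$ in the same seam, $D^\circ(r,r')=|Z_r-Z_{r'}|$. By \eqref{sandwich},
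\begin{equation}\label{seam}
d(r,r')=\wt D(r,r')\qquad\text{for $r,r'$ in the same seam.}
\end{equation}

\begin{lemma}\label{steps}
Let $(r,r')$ be a limit point of a sequence of steps. Then $r\approx r'$ or $D^\circ(r,r')=0$. If these steps are not internal to any piece, then $r,r'\in G$.
\end{lemma}
\begin{proof}
Corners of one vertex satisfy the discrete form of \eqref{relation}, which passes to the limit. Between the ends of an arc, inside its sector, labels are at least the label of the lower end. This gives $D^\circ(r,r')=0$. Two corners of minimal label in one face converge to global minima of $Z$ on one circle. These satisfy $D^\circ=0$ and belong to $G$.

A vertex outside every $T\setminus\{a,b\}$ lies in a tree grafted at a junction, so its corners converge to cut times. The sector of a non-internal arc contains such a corner. The ends of the arc have the smallest label of the sector, up to $1$, so their limits belong to $G$.
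\end{proof}

\section{Identification of the limiting metric}\label{identification}
\subsection{Points at distance zero}
\begin{lemma}\label{classes}
Almost surely, every class of the relation $\{D^\circ=0\}$ is finite, and $G\cap\{Z=z\}$ is finite for every $z$. A time whose $\approx$-class is not a singleton is not a one-sided minimum of $Z$.
\end{lemma}
\begin{proof}
A class of $\{D^\circ=0\}$ consists of the times where $Z=z$ in an arc, or a whole circle, on which $Z\geq z$. The cut times divide this arc into finitely many parts, each contained in some $\T_T$. Each part contains at most three such times, by Theorem \ref{known}(2). The times of one seam with a given label lie in one class, which gives the second claim.

For the last claim, consider first a time that does not visit a junction. Its $\approx$-class lies in a single $\T_T$, and Theorem \ref{known}(2) applies. A time that visits a junction is approached from both sides by floor times with smaller labels. Indeed, a Brownian bridge takes values below each of its endpoint values arbitrarily close to that endpoint.
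\end{proof}

\begin{proposition}\label{zero}
Almost surely, for all $s,t\in\wt\T$,
\[ d(s,t)=0\iff \wt D(s,t)=0\iff s\approx t\ \text{ or }\ D^\circ(s,t)=0. \]
\end{proposition}
\begin{proof}
The implications from right to left are clear. Suppose that $d(s,t)=0$, and put $z=Z_s$. Take paths of length $o(\beta_n)$ in $\wt Q_n$ between corners that converge to $s$ and $t$. Along a subsequence, the sets of corners that record these paths converge in the Hausdorff sense to a compact set $F\subset\{Z=z\}$.

We claim that $F$ is finite. Let $r\in F$ be the limit of corners $c_n$ of the paths. Follow the $n$-th path from $c_n$ until it ends or is about to make a non-internal step. Let $r'$ be a limit point of the corners reached. By Lemmas \ref{steps} and \ref{classes}, $r'$ belongs to the finite set $\{t\}\cup(G\cap\{Z=z\})$. If $r\neq r'$, then along a subsequence the steps followed are all internal to one piece $T$. Lemma \ref{copy}(2) gives $D_T(r,r')=0$. There are finitely many pieces, and the classes of $\{D_T=0\}$ are finite. This proves the claim.

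Split $F$ into any two non-empty parts. For large $n$, the path stays close to $F$ and comes close to both parts. So one of its steps goes from a small neighbourhood of one part to a small neighbourhood of the other. By Lemma \ref{steps}, some point of the first part is related to some point of the second by $\approx$ or by $\{D^\circ=0\}$. Hence $s$ and $t$ are joined by a finite chain of such relations.

A time related to a different time by $\{D^\circ=0\}$ is a one-sided minimum. By Lemma \ref{classes}, a chain of distinct times cannot use both relations. Each of the two is transitive, which completes the proof.
\end{proof}

\subsection{Local comparison with the sphere}
\begin{proposition}\label{local}
Almost surely the following holds. Let $P$ be a class of $\{d=0\}$ that does not meet $G$. There are a piece $T$ and $\rho>0$ such that
\[ d(s,t)=D_T(s,t)=\wt D(s,t)\qquad\text{whenever } d(s,P)<\rho\text{ and }d(t,P)<\rho. \]
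\end{proposition}
\begin{proof}
{\bf 1. The position of $P$.} We use Proposition \ref{zero}. If $P$ is a class of $\{D^\circ=0\}$, it lies in an arc on which $Z$ is at least its value on $P$. This arc contains no cut time, since $P\cap G=\emptyset$. If $P$ is a $\approx$-class away from the core, it lies in one excursion of $X-\underline X$. In both cases $P$ lies between two consecutive cut times. Otherwise $P$ visits a point of a spine other than $a,b,w$, and the label of this point exceeds $m$. After renaming the ends and sides of the piece, we have in all cases
\[ P\subset O:=I_a\cup\{r\in J_a:Z_r>m\}. \]
The set $O\setminus G$ is open, and the compact sets $\{d(\cdot,P)\leq3\rho\}$ decrease to $P$ as $\rho\downarrow0$. Choose $\rho$ so that $\{d(\cdot,P)\leq3\rho\}\subset O\setminus G$.

{\bf 2. The inequality $D_T\leq d$.} Let $s,t$ be as in the statement. Take geodesics of $\wt Q_n$ between corners converging to $s$ and $t$. All limit points of their corners lie in $\{d(\cdot,P)\leq3\rho\}$. By Lemma \ref{steps}, for large $n$ all their steps are internal to $T$. By the definition of $O$, for large $n$ all their arcs satisfy the assumption of Lemma \ref{copy}(3). So these geodesics are paths in $Q^{a,I}$, and $D_T(s,t)\leq d(s,t)<2\rho$. Taking $t\in P$ also gives $D_T(s,P)<\rho$.

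{\bf 3. The inequality $\wt D\leq D_T$.} Let $G_T$ be the set of $r\in\T_T$ such that $Z_r$ is the minimum of $Z$ on an arc of $\T_T$ from $r$ to one of the two gluing points. This set is closed. Stopping the arc at the first gluing point shows that $G_T\subset G$.

We claim that $D_T(P,G_T)>0$. Otherwise $D_T(r,r')=0$ for some $r\in P$ and $r'\in G_T$. By Theorem \ref{known}(2), either $r\approx r'$, or $Z\geq Z_r=Z_{r'}$ on an arc of $\T_T$ between them. If this arc contains a gluing point, then $r\in G_T$. In the other cases $r'\in P$. Each conclusion contradicts $P\cap G=\emptyset$. We may thus decrease $\rho$ so that $3\rho<D_T(P,G_T)$.

Consider a chain \eqref{chain} from $s$ to $t$ in $\T_T$ with total cost below $2\rho$. Suppose that the arc realizing some $D_T^\circ(s_i,t_i)$ contains a gluing point. A time $r$ at which $Z$ is minimal on this arc belongs to $G_T$, and
\[ D_T(s_i,r)\leq Z_{s_i}-Z_r\leq D_T^\circ(s_i,t_i). \]
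Then $D_T(P,r)<3\rho$, which is impossible. So every arc used lies inside $I$ or $J$. The chain is therefore also a chain in $\wt\T$, with no greater cost. This proves $\wt D(s,t)\leq D_T(s,t)$, and \eqref{sandwich} gives equality throughout.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
By Proposition \ref{zero}, $d$ and $\wt D$ are metrics on the same quotient $\wt S$. Both are continuous on $\wt\T^2$, so both induce the quotient topology. The space $(\wt S,d)$ is geodesic, being a compact limit of rescaled graphs. We use the word seam also for the image of a seam in $\wt S$.

Let $\Gamma:[0,R]\to\wt S$ be a $d$-geodesic with unit speed. Let $u$ be the largest time such that $\wt D(\Gamma(0),\Gamma(u))\leq u$, and suppose that $u<R$. There are two cases.
\begin{itemize}
\item The path meets the seams at times $u_k>u$ that decrease to $u$. Then one seam contains infinitely many of the points $\Gamma(u_k)$, and hence contains $\Gamma(u)$. By \eqref{seam}, $\wt D(\Gamma(u),\Gamma(u_k))=u_k-u$ for those $k$.
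\item The path avoids the seams on some interval $(u,u']$. Proposition \ref{local} and compactness give $\wt D(\Gamma(v),\Gamma(u'))\leq u'-v$ for all $v\in(u,u')$. By continuity this also holds for $v=u$.
\end{itemize}
Both cases contradict the maximality of $u$. So $u=R$, and $\wt D\leq d$. With \eqref{sandwich} we obtain $d=\wt D$.

The subsequence in Section \ref{setup} was extracted from an arbitrary sequence. Hence
\begin{equation}\label{full}
d_n\longrightarrow\wt D\quad\text{in law, along the full sequence.}
\end{equation}
The distance between two vertices of $Q_n$ is the smallest distance between their lifts. By \eqref{quotient}, the rescaled distances in $Q_n$ converge to $D$, jointly with \eqref{full}. The last part of the proof of Lemma \ref{apriori} now gives the joint GHP convergence of $Q_n$ to $S$ and of $\wt Q_n$ to $\wt S$. \qed

\subsection{Proof of Theorems \ref{topology} and \ref{cover}}\label{prooftop}
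We use Moore's theorem for surfaces (\cite{RS}, \cite[Section 25]{Dav}): if a continuous map from a closed surface onto a metric space has cell-like fibres, then the space is homeomorphic to the surface. Points, finite trees and closed discs are cell-like.

{\bf 1. A model of $\Sigma$.} Consider the closed Jordan domain
\[ B=\{re^{2\pi is}:0\leq r\leq 1+Z_s-\min Z\}, \]
whose boundary is parametrized by $s\in\T$. Partition it into \emph{leaves}: the closed unit disc, and the components of $B\cap\{|z|=r\}$ for $r>1$. Each leaf meets $\partial B$ in exactly one class of $\{D^\circ=0\}$.

Next extend $X$ to $\R$ by $X_{s+1}=X_s-2\kappa$, and choose $C$ such that $X_s>-2\kappa s-C$ for all $s$. Let $A$ be the quotient of
\[ \{(s,y):-2\kappa s-C\leq y\leq X_s\} \]
by the translation $(s,y)\mapsto(s+1,y-2\kappa)$. It is a closed annulus. Its leaves are the components of the horizontal lines, which are segments or points. The leaf starting from the lower boundary at height $y\in(-2\kappa,0]$ meets the graph of $X$ at the floor times of height $y$. Every other leaf meets the graph in one $\approx$-class away from the core.

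Glue $\partial B$ to the graph of $X$ according to the parameter $s$. This gives a disc whose boundary is parametrized by $-y\in\R/2\kappa\Z$. Identifying boundary points with the same image under $\pi$ gives $\Sigma$.

{\bf 2. The homeomorphism.} Define $\Phi:\Sigma\to S$ by sending each leaf to the point of $S$ given by its times. The relation ``the time $s$ lies on the leaf of $x$'' is closed on both $A$ and $B$, because $X$ and $Z$ are continuous. So $\Phi$ has a closed graph and is continuous. It is clearly onto.

By Proposition \ref{zero} and \eqref{quotient}, a point of $S$ is a class of $\approx$ or a class of $\{D^\circ=0\}$. If it is a $\approx$-class with several times, Lemma \ref{classes} shows that its leaves in $B$ are points. The fibre is then a segment, or two or three segments joined at a point of $\mathsf C$. Otherwise all its times are $\approx$-singletons. They are not floor times, so their leaves in $A$ are points, and the fibre is a point, an arc or a closed disc. Moore's theorem shows that $S$ is homeomorphic to $\Sigma$. With two copies of $A\cup B$, the same proof shows that $\wt S$ is homeomorphic to $\wt\Sigma$.

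{\bf 3. The cover.} The involution $\sigma$ is an isometry of $\wt S$. The times $s$ and $\sigma s$ lie on different circles, and they are not $\approx$-related because $\sigma$ acts freely on $\wt\Sigma$. By Proposition \ref{zero}, $\sigma$ has no fixed point in $\wt S$. By \eqref{quotient}, $\wt S\to S$ is then a double cover and a local isometry. Since $\wt S$ is orientable and $S$ is not, it is the orientation cover.

One-sided loops are those whose lifts join a point to its image under $\sigma$. The shortest one in $S$ therefore has length $\min_s\wt D(s,\sigma s)$, which is positive by compactness. In $Q_n$ the rescaled length is $\min_sd_n(s,\sigma s)+o(1)$. Theorem \ref{cover} follows from \eqref{full}.

{\bf 4. The dimension.} By Lemma \ref{ac}, $Z$ is H\"older of every order below $1/4$. Since $D\leq D^\circ$, the dimension of $S$ is at most $4$. For the lower bound, take a point of a spine other than $a,b,w$. Its class avoids $G$, by Lemma \ref{classes}, because every time in $G$ is a cut time or a one-sided minimum. By Proposition \ref{local}, a neighbourhood of this point is isometric to a set of positive volume in $\T_T/\{D_T=0\}$. Theorem \ref{known}(3) shows that $\wt S$, and hence $S$, has dimension at least $4$. \qed

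\section{Non-contractible loops in the Brownian projective plane}\label{application}
For $h=1$ the core of $M_n$ is the central curve of a M\"obius strip. Untwisting the strip gives an annulus, and so relates the projective plane to the sphere with two marked points. This yields an identity for every $n$.

We need Miermont's bijection with two sources \cite[Section 2]{Mie09}; see also \cite{BG}. It takes a planar quadrangulation $q$ with $n$ faces, two vertices $x_1,x_2$ at distance $r$, and integers $\delta_1,\delta_2$, defined up to a common shift, with $|\delta_1-\delta_2|<r$ and $r+\delta_1-\delta_2$ even. It returns a labelled planar map with $n$ edges and two numbered faces, and it respects the uniform laws. The quadrangulation is recovered by performing the chiral closure in each face, with centre $x_i$ in face $i$. The smallest label on face $i$ is $\delta_i+1$.

\begin{proposition}\label{discrete}
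Let $h=1$, and let $L_n$ be the length of the shortest non-contractible closed walk through a uniform vertex of $Q_n$. Let $(q,x_1,x_2,k)$ be uniform among planar quadrangulations with $n$ faces, equipped with two vertices and an integer $0<k<r:=d_q(x_1,x_2)$. Then
\[ L_n\overset{\rm law}{=}2\max(k,r-k). \]
\end{proposition}
\begin{proof}
We may take the vertex to be $v_*$, so that $L_n$ is the distance between its two lifts. Shift the labels so that $\ell(v_*)=0$, and let $m$ be the smallest label on the core. A path between the two lifts must visit a vertex incident to both faces of $\wt M_n$, that is, a vertex of the lifted core. Such a vertex $v$ is at distance $\ell(v)$ from both lifts. Hence $L_n=2m$, or, for an arbitrary shift of the labels,
\begin{equation}\label{Ln}
L_n=2\big(m-\min\nolimits_{M_n}\ell+1\big).
\end{equation}

The map $M_n$ is described by a length $K$, a closed walk of $K$ labels, and two labelled trees at each of the $K$ vertices, with $n$ edges in all. Each such description has weight proportional to $1/K$, which accounts for the choice of the origin. A uniform labelled planar map with two numbered faces is described by the same data with the same weights. So $m-\min\ell$ has the same law in both models.

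In the planar model, the argument above gives $r=(m-\delta_1)+(m-\delta_2)$. Thus $k=m-\delta_1$ runs through $1,\dots,r-1$ as the delays vary. Finally, $m-\min\ell+1=\max(k,r-k)$, and \eqref{Ln} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
In Proposition \ref{discrete}, the law of $r$ is that of the distance between two uniform vertices of a uniform planar quadrangulation, weighted by $(r-1)_+$. Given $r$, the integer $k$ is uniform. The rescaled radius of a uniform planar quadrangulation has bounded moments \cite{CS}, so the rescaled weights are uniformly integrable. By Theorem \ref{known}(1), $(r/\beta_n,k/r)$ converges in law to $(\widehat R,U)$. Note that $2\max(U,1-U)$ has the same law as $1+U$.

On the other hand, \eqref{full} shows that $L_n/\beta_n$ converges in law to $\wt D(s,\sigma s)$ at an independent uniform time $s$. In the projective plane the non-contractible loops are the one-sided ones, so this limit is $L$.
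\end{proof}

\appendix
\section{Counting estimates}\label{appendix}
Let $p_k(x)$ be the probability that $k$ independent uniform steps in $\{-1,0,1\}$ add up to $x$. Let $q_j(t)$ be the probability that a simple random walk first hits $-j$ at time $t$. There are $2^tq_j(t)$ plane forests with $j$ trees and $(t-j)/2$ edges. We use the local limit theorem and the standard bounds $p_k(x)\leq Ck^{-1/2}$ and $q_j(t)\leq Cj^{-2}$.

\begin{proof}[Proof of Proposition \ref{coding}]
There are finitely many rooted schemes. Fix one, with edge set $E$, together with the lengths $k_e$ and the labels $l_v$ of its vertices relative to the root. The corresponding maps have total weight
\begin{equation}\label{weight}
\frac{12^n}{4|E|}\;q_{2K}(2n)\prod_{e\in E}p_{k_e}(l_{e^+}-l_{e^-}),
\end{equation}
with $4K$ in place of $4|E|$ if $h=1$. Put $\kappa=K/\sqrt{2n}$. Then
\[ q_{2K}(2n)=\frac Kn\,4^{-n}\binom{2n}{n-K}\leq\frac Cn\,\kappa e^{-\kappa^2}, \]
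and $nq_{2K}(2n)$ is asymptotic to a constant times $\kappa e^{-2\kappa^2}$, uniformly for $\kappa$ in compact subsets of $(0,\infty)$.

Choose a spanning tree of the scheme. By Euler's formula it omits $h$ edges. In \eqref{weight}, bound the factor of each omitted edge by $Ck_e^{-1/2}$. The remaining factors $p_{k_e}$ form a probability law on the labels, which is tight after rescaling when the rescaled lengths are bounded. The function $x^{-1/2}$ is integrable at $0$. So for $h\geq2$ the total weight of the scheme is
\[ O\big(12^n\,n^{-1+|E|/2-h/4}\big), \]
and the contribution from outside a large compact set of rescaled parameters, with positive lengths, is an arbitrarily small multiple of this order. On compact sets, the local limit theorem gives this order exactly, with the density \eqref{density}. Only the schemes with the most edges survive, namely those with all degrees equal to $3$. The case $h=1$ is the same, with the additional factor $1/K$.

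Given these parameters, the labels along the edges are independent bridges with steps in $\{-1,0,1\}$. The grafted trees form an independent uniform labelled forest with $2K$ trees and contour length $2n$. We now use the invariance principles of \cite{Bet10}. When the rescaled parameters converge, with positive lengths, such bridges converge to Brownian bridges. The walk of such a forest and its labels relative to the roots converge jointly to $(X,W)$. The convergence of $Z_n$ follows by composition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ac}]
Define a reference law $\nu_n$ as follows. Choose $N$ uniformly in $\{1,\dots,n\}$, a uniform rooted labelled plane tree with $N$ edges and root vertex $a$, a uniform vertex $b$, and independent fair signs. By Proposition \ref{random}, the rescaled data converge under $\nu_n$ to those of a Brownian sphere with uniform volume. Call the limit law $\nu$.

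Let $k$ be the distance from $a$ to $b$ in the tree, and let $\delta=\ell(b)-\ell(a)$. Under $\nu_n$, the probability that $a$ and $b$ are leaves and that $(N,k,\delta)$ takes a given value is
\[ \frac1n\cdot\frac{2^{2N-2}\,q_{2k-2}(2N-2)}{\binom{2N}{N}}\cdot p_k(\delta)\ \geq\ c\,n^{-7/4}. \]
The bound is uniform when $(N/n,k/\sqrt n,\delta/n^{1/4})$ stays in a compact subset of $(0,1]\times(0,\infty)\times\R$.

Now fix a scheme and one of its pieces, with parameters $(N,k,\delta)$. For $R>1$, let $\mathcal E_R$ be the event that the rescaled edge lengths lie in $[1/R,R]$, the rescaled labels of the vertices of the scheme lie in $[-R,R]$, and $N\geq n/R$. By Proposition \ref{coding},
\[ \eta_R:=\limsup_n\mathbb P(\mathcal E_R^c)\longrightarrow0\qquad\text{as }R\to\infty. \]
For parameters allowed by $\mathcal E_R$ we have three bounds, with constants depending on $R$.
\begin{itemize}
\item By \eqref{weight}, each value of $k$ has probability $O(n^{-1/2})$.
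\item Given the lengths and the labels $l_v$, each value of $\delta$ has probability
\[ \frac{p_k(\delta)\,p_{k_e-k}(\Delta-\delta)}{p_{k_e}(\Delta)}=O(n^{-1/4}), \]
where $\Delta$ is the increment of the label along the edge $e$ that carries the piece.
\item The trees of the forest are exchangeable. So, given the labelled core, each value of $N$ has probability
\[ \frac{q_{2k-2}(2N-2)\;q_{2K-2k+2}(2n-2N+2)}{q_{2K}(2n)}=O(n^{-1}). \]
\end{itemize}
Thus each value of $(N,k,\delta)$ occurs together with $\mathcal E_R$ with probability $O(n^{-7/4})$.

Given $(N,k,\delta)$ and the parameters of the scheme, the piece is uniform among the labelled trees with these values in which $a$ and $b$ are leaves. Its signs are independent and fair by Lemma \ref{copy}(1). This is also the conditional law under $\nu_n$. Hence the law of the signed piece, restricted to $\mathcal E_R$, is at most $C_R\,\nu_n$.

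Tightness follows. Any limit law $\nu'$ satisfies $\nu'(f)\leq C_R\,\nu(f)+\eta_R$ for continuous $f$ with values in $[0,1]$, and then for all such Borel $f$. Letting $R\to\infty$ shows that $\nu'$ gives no mass to $\nu$-null sets.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARS} M. Ang, G. Remy, X. Sun, \emph{The moduli of annuli in random conformal geometry}, arXiv:2203.12398.
\bibitem{Bet10} J. Bettinelli, \emph{Scaling limits for random quadrangulations of positive genus}, Electron. J. Probab. 15 (2010).
\bibitem{Bet12} J. Bettinelli, \emph{The topology of scaling limits of positive genus random quadrangulations}, Ann. Probab. 40 (2012).
\bibitem{Bet22} J. Bettinelli, \emph{A bijection for nonorientable general maps}, Ann. Inst. Henri Poincar\'e D 9 (2022).
\bibitem{BM17} J. Bettinelli, G. Miermont, \emph{Compact Brownian surfaces I. Brownian disks}, Probab. Theory Related Fields 167 (2017).
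\bibitem{BM22} J. Bettinelli, G. Miermont, \emph{Compact Brownian surfaces II. Orientable surfaces}, arXiv:2212.12511.
\bibitem{BG} J. Bouttier, E. Guitter, \emph{The three-point function of planar quadrangulations}, J. Stat. Mech. (2008).
\bibitem{Car} J. Cardy, \emph{Conformal invariance and surface critical behavior}, Nuclear Phys. B 240 (1984).
\bibitem{CD} G. Chapuy, M. Do{\l}\k{e}ga, \emph{A bijection for rooted maps on general surfaces}, J. Combin. Theory Ser. A 145 (2017).
\bibitem{CMS} G. Chapuy, M. Marcus, G. Schaeffer, \emph{A bijection for rooted maps on orientable surfaces}, SIAM J. Discrete Math. 23 (2009).
\bibitem{CS} P. Chassaing, G. Schaeffer, \emph{Random planar lattices and integrated superBrownian excursion}, Probab. Theory Related Fields 128 (2004).
\bibitem{CER} S. Collier, L. Eberhardt, V. A. Rodriguez, \emph{Liouville theory on arbitrary surfaces and Virasoro crossing kernels}, arXiv:2612.03690.
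\bibitem{Dav} R. J. Daverman, \emph{Decompositions of Manifolds}, Academic Press, 1986.
\bibitem{GRW} C. Guillarmou, R. Rhodes, B. Wu, \emph{Conformal bootstrap for surfaces with boundary in Liouville CFT. Part II: spectral resolution and bootstrap}, arXiv:2610.03539.
\bibitem{Gui} E. Guitter, \emph{Distance statistics in large toroidal maps}, J. Stat. Mech. (2010).
\bibitem{Hik} Y. Hikida, \emph{Liouville field theory on an unoriented surface}, JHEP 05 (2003) 002.
\bibitem{LG07} J.-F. Le Gall, \emph{The topological structure of scaling limits of large planar maps}, Invent. Math. 169 (2007).
\bibitem{LG10} J.-F. Le Gall, \emph{Geodesics in large planar maps and in the Brownian map}, Acta Math. 205 (2010).
\bibitem{LG13} J.-F. Le Gall, \emph{Uniqueness and universality of the Brownian map}, Ann. Probab. 41 (2013).
\bibitem{LGP} J.-F. Le Gall, F. Paulin, \emph{Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere}, Geom. Funct. Anal. 18 (2008).
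\bibitem{Mie09} G. Miermont, \emph{Tessellations of random maps of arbitrary genus}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{Mie13} G. Miermont, \emph{The Brownian map is the scaling limit of uniform random plane quadrangulations}, Acta Math. 210 (2013).
\bibitem{RS} J. H. Roberts, N. E. Steenrod, \emph{Monotone transformations of two-dimensional manifolds}, Ann. of Math. 39 (1938).
\bibitem{Wu} B. Wu, \emph{Conformal bootstrap on the annulus in Liouville CFT}, arXiv:2203.11830.
\end{thebibliography}
\end{document}
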